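\documentclass[a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{hyp}{Hypothesis}
\renewcommand{\thehyp}{\Alph{hyp}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\sH}{\mathsf H}
\newcommand{\bH}{\bar H}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Tr}{Tr}

\title[Screening in the Kondo Model]{On the Screening of the Impurity Spin\\ in the Kondo and Anderson Models}
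\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Kondo effect at zero temperature. A spin $\frac12$ that is coupled antiferromagnetically to a metallic Fermi sea has finite magnetic susceptibility, however small the coupling $J>0$ is. The susceptibility is at most $e^{C/J}$, which is the order predicted by the renormalization group. The result holds for general band structures, including lattice fermions in every dimension. We also prove finite susceptibility for the Anderson impurity model at every repulsion. The proof represents the system as a ferromagnetic height function and shows, by the FKG inequality, that its total magnetic moment is strictly less than $\frac12$. Complex spin rotations then show that such a moment has to vanish.
\end{abstract}

\maketitle

\section{Introduction}

A two-level system in contact with a gapless field may keep fluctuating between its two states, or it may freeze in one of them. In the infrared-divergent spin boson model both occur. Betz, Hinrichs, Kraft and Polzer \cite{BHKP} proved that this model loses its ground state at large coupling, building on work of Spohn \cite{Spohn}. At small coupling a ground state exists, and a sufficient condition for this is a finite magnetic susceptibility \cite{HHS,HP}. These results rest on an exact duality with an Ising chain, whose interaction decays like the inverse square of the distance in the physical case.

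This chain was introduced by Anderson, Yuval and Hamann \cite{AYH} in order to understand the Kondo model \cite{Kondo}, in which a spin $\frac12$ interacts with the conduction electrons of a metal through an exchange coupling $J$. The Kondo effect is the statement that for $J>0$ the spin never freezes. It is screened by the electrons, and its susceptibility at zero temperature is finite. The susceptibility is predicted to be of order $1/T_K$, where $\log T_K\sim-1/(\rho J)$ and $\rho$ is the density of states at the Fermi level. This picture is supported by scaling arguments \cite{AndersonScaling}, by Wilson's numerical renormalization group \cite{Wilson}, by Fermi liquid theory \cite{Nozieres}, and by the Bethe ansatz for a model with linear dispersion and a special cutoff \cite{Andrei,Wiegmann}.

The effect is difficult to prove because the effective coupling grows at low energies, so that perturbation theory fails for every $J>0$. Mattis \cite{Mattis} showed that the ground state is a singlet in finite volume, but this does not exclude a free moment in the thermodynamic limit. Benfatto, Gallavotti and Jauslin \cite{BGJ} exhibited the effect in a hierarchical version of the model. Much is known about the transition of the inverse-square Ising chain, see \cite{ACCN} and the recent work \cite{Bhattacharya}. For electrons in a band, however, the weight of a spin history is a product of determinants, and the Ising chain describes only its long-time asymptotics. The errors matter, since weak coupling corresponds to a point within distance $O(J)$ of the critical point. To our knowledge, screening has not been proved for the Kondo model on a lattice.

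\smallskip
In this article we prove it for every $J>0$ and every band with a smooth positive density of states at the Fermi level (Theorem~\ref{thm:kondo}). We prove the same for the Anderson model \cite{AndersonModel} at every repulsion (Theorem~\ref{thm:anderson}).

As in \cite{BHKP}, the starting point is a correlation inequality for a Euclidean representation. We apply it to the spin and the electrons together. The magnetic moment enclosed within a given distance of the impurity is a height function, and it satisfies the FKG inequality. The total moment is therefore at most what it would be if the impurity were frozen in the up state. The frozen system is free, and its moment is $\frac12(1-\gamma)$ with $\gamma>0$ of order $J$.

The second step uses the spin currents of the electrons. A spin flip changes the local moment by one unit. If the impurity and its surroundings can store at most $\frac12(1-\gamma)$ in either direction, then at least $\gamma$ has to be radiated. This suppresses spin flips at energy $E$ by a factor $E^{\gamma^2}$. By rotation invariance the same factor suppresses the moment itself, so $\gamma$ increases as the energy is lowered. Iteration drives $\gamma$ to $1$, and the susceptibility is finite once $\gamma^2>\frac12$.

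Several ingredients have well-known origins. Positivity of the expansion in the chain basis is used in numerical work \cite{Yoo}, and the FKG inequality is a standard tool for height functions \cite{BHM}. The exponent $\gamma^2$ is that of the X-ray edge problem \cite{ND,Schotte}. We derive it by the complex rotations of McBryan and Spencer \cite{MS,KomaTasaki}, in the form of Davies' method for heat kernels \cite{Davies}. Spin currents were brought to the Kondo problem by Affleck \cite{Affleck}. Our iteration is a one-sided version of Anderson's scaling equation \cite{AndersonScaling}.

\smallskip
Some predictions remain unproved here. We do not obtain a matching lower bound on the susceptibility, nor the constant $1/\rho$ in the exponent. We also do not treat positive temperature or the phase shift of the electrons. For several channels the height function is no longer ferromagnetic, and new ideas are needed.

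\subsection*{Structure of the Article}
Section~\ref{sec:model} introduces the models and states the results. Section~\ref{sec:height} contains the height representation and the bound on the total moment. In Section~\ref{sec:currents} we turn such a bound into a decay estimate for spin flips, and in Section~\ref{sec:iteration} we iterate the estimate. The passage from finite to infinite systems is carried out in Appendix~\ref{app}.

\section{Screening in the Kondo Model}\label{sec:model}

\subsection{The Fermi Sea}
We describe the metal by the spectral measure $\mu$ of its one-particle Hamiltonian in the orbital to which the impurity couples. Energies are measured from the Fermi level. The one-particle space is $L^2(\mu)$, the Hamiltonian is multiplication by the variable $\eps$, and the orbital is the constant function $1$.

Let $\mathcal F$ be the fermionic Fock space of particles and holes, with two spin species $\sigma=\pm1$. It carries operators $c_\sigma(f)$, $c^*_\sigma(f)$ of norm $\|f\|$ that satisfy the canonical anticommutation relations, with $c^*_\sigma(f)$ linear in $f$. Its vacuum is the filled Fermi sea, which is annihilated by $c_\sigma(\mathbf 1_{\eps\ge0}f)$ and $c^*_\sigma(\mathbf 1_{\eps<0}f)$. The free Hamiltonian $H_0\ge0$ is the second quantization of $|\eps|$. Modes that do not couple to the impurity may be added or removed without changing any of the energies defined below.

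\begin{hyp}\label{hyp}
The measure $\mu$ is a compactly supported probability measure on $\R$. In a neighbourhood of $0$ it has a smooth and strictly positive density $\rho$.
\end{hyp}

\begin{ex}
For nearest-neighbour hopping on $\mathbb Z^d$, with the impurity coupled to one site, Hypothesis~\ref{hyp} holds whenever the Fermi energy lies inside the band and is not a critical value of the dispersion relation. No particle-hole symmetry is required.
\end{ex}

\subsection{The Kondo and Anderson Models}
Let $\hat\sigma^a$, $a=1,2,3$, be the Pauli matrices and let $S^a=\frac12\hat\sigma^a$ act on $\mathbb C^2$. The Kondo Hamiltonian on $\mathbb C^2\otimes\mathcal F$ is
\begin{equation}\label{eq:kondo}
H=H_0+V,\qquad V=\frac J2\sum_{a,\sigma,\sigma'}S^a\,\hat\sigma^a_{\sigma\sigma'}\,c^*_\sigma(1)c_{\sigma'}(1).
\end{equation}
In the Anderson model the impurity is an additional fermionic orbital $d_\sigma$. Here $S^a=\frac12\sum \hat\sigma^a_{\sigma\sigma'}d^*_\sigma d_{\sigma'}$, and with $n_\sigma=d^*_\sigma d_\sigma$ the interaction is
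\begin{equation}\label{eq:anderson}
V=\eps_d(n_++n_-)+Un_+n_-+t\sum_\sigma\big(d^*_\sigma c_\sigma(1)+c^*_\sigma(1)d_\sigma\big).
\end{equation}
In both cases $V$ is bounded and $H$ commutes with global spin rotations. We write
\[
E_0=\inf\spec H,\qquad \bH=H-E_0,\qquad P_E=\mathbf 1_{[0,E]}(\bH).
\]

There are two ways of applying a magnetic field $h$. If it acts on the impurity alone, the ground state energy is $e_\loc(h)=\inf\spec(H-hS^3)$. If it is uniform, we also replace $\eps$ by $\eps-\sigma h/2$ for electrons of spin $\sigma$, both in the Fermi sea and in $H_0$. We denote the resulting infimum of the spectrum by $e(h)$. The energy gains
\[
\Psi_\loc(h)=E_0-e_\loc(h),\qquad \Psi(h)=E_0-e(h)
\]
are even functions of $h$. For a finite system, $e_\loc(h)$ and $e(h)$ are the ground state energies of the whole system minus those of the metal alone. By Lemma~\ref{lem:limit}, our definitions agree with the thermodynamic limits of these differences.

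\subsection{Finiteness of the Susceptibility}
A free spin has $\Psi(h)=\Psi_\loc(h)=|h|/2$. Our main result is that any antiferromagnetic coupling replaces this cusp by a quadratic bound.

\begin{thm}\label{thm:kondo}
Assume Hypothesis~\ref{hyp} and let $J_1>0$. There is a constant $C$, depending only on $\mu$ and $J_1$, such that for $0<J\le J_1$ the Kondo model has the following properties, with $T_*=e^{-C/J}$.
\begin{enumerate}
\item[(i)] $0\le\Psi_\loc(h)\le h^2/T_*$ for all $h\in\R$.
\item[(ii)] $|\Psi(h)|\le h^2/T_*$ for $|h|\le1/C$.
\item[(iii)] For every $0<p<1$ there is $C_p$, independent of $J$, such that $\|P_ES^aP_E\|\le C_p(E/T_*)^p$ for all $E>0$ and $a=1,2,3$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:anderson}
Assume Hypothesis~\ref{hyp} and let $\eps_d\in\R$, $U\ge0$ and $t>0$. Then \textup{(i)--(iii)} hold for the Anderson model, with constants $T_*>0$, $C$ and $C_p$ that depend on the parameters.
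\end{thm}

\begin{rem}
The function $\Psi_\loc$ is convex, and its derivative is the magnetization of the impurity. By (i), this magnetization is at most $4|h|/T_*$ in absolute value.
\end{rem}

\begin{rem}
Because of the orthogonality catastrophe, $H$ is not expected to have a ground state in Fock space. Statement (iii) avoids this issue. It implies that along any sequence of unit vectors with $\langle\psi_n,\bH\psi_n\rangle\to0$,
\[
\limsup_{n\to\infty}\,\langle S^3\psi_n,e^{-\tau\bH}S^3\psi_n\rangle=O(\tau^{-2p})\qquad(\tau\to\infty)
\]
for every $p<1$. Fermi liquid theory predicts $\tau^{-2}$.
\end{rem}

From now on, $C$ and $c$ denote positive constants that may change from line to line. They depend only on $\mu$ and $J_1$. We give the proofs for the Kondo model. Unless stated otherwise they apply verbatim to the Anderson model, if $J$ is replaced by $1$ in all error terms and the constants may depend on $\eps_d,U,t$.

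\section{The Kondo Model as a Height Function}\label{sec:height}

The aim of this section is the following bound on the total moment.

\begin{prop}\label{prop:moment}
There are $c_0,h_0>0$ such that $\Psi(h)\le\frac12(1-c_0J)|h|$ for $|h|\le h_0$.
\end{prop}

We first let $\mu$ be supported on $L<\infty$ points. Let $\sH$ be the Hamiltonian of the whole system, without subtracting the energy of the Fermi sea, and let $\Sigma$ be the third component of its total spin. We compare $\sH$ with a free Hamiltonian $\sH'$.

In the Kondo model, $\sH'$ is the compression of $\sH$ to the subspace $S^3=\frac12$. It describes free electrons with the potential $\sigma J/4$ on the orbital $1$. In the Anderson model we set $\sH'=\sH+Un_-(1-n_+)$. It describes free electrons whose impurity level is $\eps_d$ for $\sigma=+1$ and $\eps_d+U$ for $\sigma=-1$.

\begin{lem}\label{lem:FKG}
For all $\beta>0$ and $h\ge0$,
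\[
\frac{\Tr e^{-\beta(\sH-h\Sigma)}}{\Tr e^{-\beta\sH}}\le\frac{\Tr e^{-\beta(\sH'-h\Sigma)}}{\Tr e^{-\beta\sH'}}.
\]
\end{lem}

\begin{proof}
Orthonormalizing $1,\eps,\eps^2,\dots$ turns the metal into a chain with sites $j=1,\dots,L$ and nonzero nearest-neighbour hopping amplitudes. The impurity couples to site $1$. Let $n_{j,\sigma}$ be the occupation numbers.

Consider the Kondo model. We label the basis vectors by heights $\eta=(\eta_j)_{|j|\le L}$, where
\[
\eta_0=S^3,\qquad \eta_j=\eta_{j-1}+n_{j,+},\qquad \eta_{-j}=\eta_{-j+1}-n_{j,-}\qquad(1\le j\le L).
\]
The admissible heights are those with $\eta_0=\pm\frac12$ and $\eta_j-\eta_{j-1}\in\{0,1\}$ for $-L<j\le L$. They form a distributive lattice under pointwise minimum and maximum. The total spin $\Sigma=\frac12(\eta_L+\eta_{-L})$ is an increasing function of $\eta$.

Order the fermionic modes as $(L,-),\dots,(1,-),(1,+),\dots,(L,+)$. Every off-diagonal term of $\sH$ moves a fermion between two neighbours in this order, so the Jordan--Wigner transformation produces no strings. A hop within the metal changes exactly one height $\eta_j$ with $0<|j|<L$. The spin-flip term moves a fermion between $(1,+)$ and $(1,-)$ and changes only $\eta_0$. After changing the signs of some modes, we therefore have
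\[
\sH=D-\sum_{|j|<L}t_jF_j,\qquad t_j>0.
\]
Here $D$ is diagonal, and $F_j(\eta,\eta')$ is $1$ if $\eta$ and $\eta'$ differ exactly at $j$, and $0$ otherwise.

The function $D$ is a sum of functions of single heights. Indeed, the on-site energies are linear in $\eta$. The remaining term is $\frac J2\eta_0(\eta_1+\eta_{-1}-2\eta_0)$, and its products $\eta_0\eta_{\pm1}$ can be eliminated using $(\eta_{\pm1}-\eta_0)^2=\pm(\eta_{\pm1}-\eta_0)$.

Now write $e^{-\beta\sH}=\lim_{m\to\infty}\big(e^{-\delta D}\prod_j(1+\delta t_jF_j)\big)^m$ with $\delta=\beta/m$. The trace of the product is a sum over closed sequences of admissible heights, in which the two members adjacent to a factor $1+\delta t_jF_j$ agree away from $j$. These sequences again form a distributive lattice. The weight of a sequence is a product of positive functions of single heights and of factors $(\delta t_j)^{|\eta_j-\eta'_j|}$. The function $(a,b)\mapsto-|a-b|$ is supermodular, so the weight satisfies the FKG lattice condition once $\delta t_j\le1$ for all $j$. By \cite{FKG}, increasing functions are then positively correlated.

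Both $e^{\beta h\Sigma}$ and the indicator of the event that $\eta_0=\frac12$ along the whole sequence are increasing. Hence conditioning on this event can only raise the expectation of $e^{\beta h\Sigma}$. The conditioned measure is the one associated with $\sH'$, and the claim follows as $m\to\infty$.

In the Anderson model we regard the impurity as site $0$ and use the heights $\eta_{j,\sigma}=\sigma\sum_{i=0}^jn_{i,\sigma}$. The same construction gives an FKG measure for $\sH'$, and $\Sigma$ is increasing. The weight for $\sH$ is obtained by multiplying with $\exp(\delta U\sum n_-(1-n_+))$, where the sum runs over the $m$ time steps. This factor is decreasing in the heights, so it can only lower the expectation of $e^{\beta h\Sigma}$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:moment}}]
Put $F(z)=\int(\eps-z)^{-1}\mu(\mathrm d\eps)$, and let $\mu$ be finitely supported at first. For real $\nu$, adding the potential $v$ on the orbital $1$ changes the number of one-particle levels below $\nu$ by $-\xi_v(\nu)$, where
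\[
\xi_v(\nu)=\tfrac1\pi\arg\big(1+vF(\nu+i0)\big).
\]
This is the usual formula for a perturbation of rank one, valid for almost every $\nu$. The derivative of the ground state energy of free fermions with respect to the Fermi level is minus their number. Letting $\beta\to\infty$ in Lemma~\ref{lem:FKG} and subtracting the energies of the metal, we thus obtain for $h\ge0$
\begin{equation}\label{eq:frozen}
\Psi(h)\le\frac h2-\int_0^{h/2}\big(\xi_{J/4}(\nu)-\xi_{-J/4}(-\nu)\big)\dd\nu.
\end{equation}

Now let $\mu$ satisfy Hypothesis~\ref{hyp}, and approximate it weakly by finitely supported probability measures with uniformly bounded supports. For small $h$ the left side of \eqref{eq:frozen} converges by Lemma~\ref{lem:limit}. The functions $\frac1\pi\arg(1+vF(z))$ are harmonic in the upper half-plane, bounded by $1$, and converge pointwise. So their boundary values converge weakly-$*$, and \eqref{eq:frozen} holds for $\mu$.

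Near $\nu=0$ the function $F(\nu+i0)$ is continuous, with imaginary part $\pi\rho(\nu)>0$. There we have $\xi_{-J/4}\le0$ and
\[
\xi_{J/4}\ge\frac1\pi\sin(\pi\xi_{J/4})=\frac{J\rho}{4\,|1+JF/4|}\ge c_0J .
\]
This proves the claim for the Kondo model.

In the Anderson model, coupling a level of energy $b$ to the metal raises the number of levels below $\nu$ by $\zeta_b(\nu)=-\frac1\pi\arg(b-\nu-t^2F(\nu+i0))$, by the Schur complement formula. The same argument gives
\[
\Psi(h)\le\int_0^{h/2}\big(\zeta_{\eps_d}(\nu)-\zeta_{\eps_d+U}(-\nu)\big)\dd\nu .
\]
Near $\nu=0$ both terms are continuous and lie strictly between $0$ and $1$. Their difference is therefore at most $1-c_0$ for some $c_0>0$.
\end{proof}

\section{Spin Currents and the Decay of Spin Flips}\label{sec:currents}

\subsection{A Chiral Representation}
Choose a smooth function $0\le\chi\le1$ that equals $1$ near $0$ and has compact support in the neighbourhood from Hypothesis~\ref{hyp}. The measure $\mu'=(1-\chi^2)\mu$ is supported in $\{|\eps|\ge\Delta\}$ for some $\Delta>0$. The map $f\mapsto(\chi\sqrt\rho\,f,f)$ is an isometry from $L^2(\mu)$ into $L^2(\R,\mathrm d\eps)\oplus L^2(\mu')$ that intertwines multiplication by $\eps$.

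We work in the Fock space over this larger space. This adds only uncoupled modes, so it leaves $\Psi$ and $\Psi_\loc$ unchanged and does not decrease $\|P_ES^aP_E\|$. After a Fourier transform, the first summand becomes $L^2(\R,\mathrm dx)$ with $\eps=-i\partial_x$. The orbital becomes $(\varphi,1)$, where $\varphi$ is a Schwartz function.

Let $N$ be the number of particles and holes in the second summand, and let $K^a$ be $S^a$ plus their total spin. Since $\|V\|\le CJ$, we have
\begin{equation}\label{eq:N}
|E_0|\le CJ,\qquad \Delta N\le H_0\le\bH+CJ,\qquad \pm(K^a-S^a)\le N/2 .
\end{equation}
From now on we assume that $h_0\le\min(1,\Delta)$, and we decrease $h_0$ further when convenient.

For a complex function $g$ on $\R$, let $V[g]$ arise from $V$ by the substitutions
\[
c^*_\sigma(\varphi,1)\to c^*_\sigma(e^{\sigma g/2}\varphi,1),\qquad c_\sigma(\varphi,1)\to c_\sigma(e^{-\sigma\bar g/2}\varphi,1).
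\]
A uniform field $|h|\le h_0$ does not change the Fermi sea in the second summand. In the first summand it can be removed by a translation in $\eps$. Hence
\begin{equation}\label{eq:uniform}
e(h)=\inf\spec\big(H_0+V[-ihx]-hK^3\big).
\end{equation}
We define the effective moment by $W^3=K^3-\partial_hV[-ihx]\big|_{h=0}$. The components $W^1$ and $W^2$ are defined in the same way, with the spin quantized along the other two axes. Then $W$ transforms as a vector under global spin rotations, and Taylor's formula and \eqref{eq:N} give
\begin{equation}\label{eq:W}
\begin{gathered}
\|W^a-K^a\|\le CJ,\qquad \pm(W^a-S^a)\le C(\bH+J),\\
\big|e(h)-\inf\spec(H-hW^a)\big|\le CJh^2 .
\end{gathered}
\end{equation}
For $A\in\{S,K,W\}$ we write $A^+=A^1+iA^2$.

Let $\cT$ be the space of functions $g(x)=\int_0^\infty(a(k)\cos kx+b(k)\sin kx)\dd k$, where $a$ and $b$ are real, bounded and compactly supported in $(0,\infty)$. For $g\in\cT$, the spin current $\cJ(g)$ is the normal ordered second quantization of multiplication by $\sigma g/2$ on the first summand. We use the following standard facts \cite{MattisLieb,CR}. The operator $\cJ(g)$ is selfadjoint and bounded relative to $H_0^{1/2}$, uniformly for $g$ in a bounded subset of $H^1(\R)$. The unitary $e^{i\cJ(g)}$ implements multiplication by $e^{i\sigma g/2}$. Finally,
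\begin{equation}\label{eq:current}
[H_0,\cJ(g)]=-i\cJ(g'),\qquad[\cJ(f),\cJ(g)]=-\frac i{4\pi}\int fg'\dd x .
\end{equation}
In particular, currents with even test functions commute.

To deal with unbounded exponentials, we use the Fr\'echet space $\cD$ of vectors with $\|e^{sH_0}\psi\|<\infty$ for all $s$. The operator $\cJ(g)$ changes the value of $H_0$ by at most some $k<\infty$. Hence $\|\cJ(g)^n\mathbf 1_{H_0\le E}\|\le C_g^n(1+E+nk)^{n/2}$, and the power series of $e^{\zeta\cJ(g)}$ converges on $\cD$ for all $\zeta\in\mathbb C$. By \eqref{eq:N}, also $e^{\zeta K^3}$ and $e^{\zeta N}$ act on $\cD$. The orbital has bounded energy support, so $V$ is bounded in each of the norms of $\cD$. By the Dyson series, $e^{-tH}$ acts on $\cD$ as well. All computations below take place on $\cD$.

We let the impurity and the second summand take part in the rotation by setting
\[
\cQ(g)=\cJ(g)+g(0)K^3 .
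\]
The relations \eqref{eq:current} and the rotation invariance of $V$ give, for $\zeta\in\mathbb C$,
\begin{equation}\label{eq:rotation}
e^{\zeta\cQ(g)}He^{-\zeta\cQ(g)}=H_0+i\zeta\cJ(g')-\frac{\zeta^2}{8\pi}\|g'\|_2^2+V\big[\zeta(g-g(0))\big].
\end{equation}
The last term is identified first for imaginary $\zeta$, and then by analytic continuation of matrix elements.

\subsection{Exponential Moments of the Local Spin}
A slowly varying field acts on the impurity like a uniform one. This is the content of the next lemma.

\begin{lem}\label{lem:static}
If $u\in\cT$ is even and $|u(0)|\le h_0$, then
\[
\bH-\cQ(u)\ge-\frac1{8\pi}\|u\|_2^2-\Psi(u(0))-CJ\|u'\|_\infty .
\]
\end{lem}

\begin{proof}
Let $\theta\in\cT$ be the odd function with $\theta'=u$. By \eqref{eq:current} and \eqref{eq:rotation},
\[
e^{-i\cJ(\theta)}\big(H-\cQ(u)\big)e^{i\cJ(\theta)}=H_0+V[-i\theta]-u(0)K^3-\frac1{8\pi}\|u\|_2^2 .
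\]
Since $|\theta(x)-u(0)x|\le\|u'\|_\infty x^2$, we have $\|V[-i\theta]-V[-iu(0)x]\|\le CJ\|u'\|_\infty$. Now apply \eqref{eq:uniform}.
\end{proof}

For $0<\kappa\le h_0/6$ and $\tau>1/\kappa$ we define
\begin{equation}\label{eq:Y}
\Lambda=\log(\kappa\tau),\qquad \ell(x)=\int_{1/\tau}^\kappa\frac{\cos kx}k\dd k,\qquad Y=\cQ(\ell/\Lambda).
\end{equation}
Note that $\ell(0)=\Lambda$. The operator $Y$ measures the spin around the impurity, with a logarithmic cutoff between the distances $1/\kappa$ and $\tau$. It satisfies $YS^+=S^+(Y+1)$.

\begin{lem}\label{lem:exp}
Let $0<q\le2$, and suppose that $\Psi(h)\le M|h|$ for $|h|\le6\kappa$. Put $\Gamma=Mq\Lambda+\frac{q^2}8(\Lambda+1)$. Then
\[
\big\|e^{\pm q\Lambda Y}e^{-\tau\bH}\big\|\le e^{\Gamma+CJ},\qquad
\big\|e^{N\pm q\Lambda Y}e^{-(\tau+1/\Delta)\bH}\big\|\le Ce^{\Gamma}.
\]
\end{lem}

\begin{proof}
For $0\le t\le\tau$ let
\[
g_t(x)=q\int_{1/\tau}^\kappa\frac{\sinh kt}{\sinh k\tau}\,\frac{\cos kx}k\dd k,\qquad u_t=\partial_tg_t .
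\]
Then $g_0=0$ and $g_\tau=q\ell$. By Plancherel's theorem,
\begin{equation}\label{eq:dirichlet}
\int_0^\tau\big(\|g_t'\|_2^2+\|u_t\|_2^2\big)\dd t=\pi q^2\int_{1/\tau}^\kappa\coth(k\tau)\frac{\mathrm dk}k\le\pi q^2(\Lambda+1).
\end{equation}
For $k\tau\ge1$ we have $\cosh kt/\sinh k\tau\le3e^{-k(\tau-t)}$. Therefore
\begin{equation}\label{eq:gbounds}
0\le u_t(0)\le6\kappa,\qquad\int_0^\tau u_t(0)\dd t=q\Lambda,\qquad\int_0^\tau\big(\|g_t''\|_\infty+\|u_t'\|_\infty\big)\dd t\le C .
\end{equation}
Moreover, $|g_t(x)-g_t(0)|$ is at most $\|g_t''\|_\infty x^2$, and also at most $q(\frac14+2\log^+|x|)$. Since $\varphi$ is a Schwartz function, it follows that
\begin{equation}\label{eq:Verror}
\big\|V[\pm(g_t-g_t(0))]-V\big\|\le CJ\|g_t''\|_\infty .
\end{equation}

Let $\psi\in\cD$ be nonzero and put $\psi_t=e^{\pm\cQ(g_t)}e^{-t\bH}\psi$. All the operators $\cQ(g_t)$ commute, so
\[
\partial_t\psi_t=-\big(e^{\pm\cQ(g_t)}\bH e^{\mp\cQ(g_t)}\mp\cQ(u_t)\big)\psi_t .
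\]
We insert \eqref{eq:rotation} with $\zeta=\pm1$. The term $\pm i\cJ(g_t')$ is antisymmetric and does not affect the norm. By \eqref{eq:Verror} and Lemma~\ref{lem:static},
\[
\partial_t\log\|\psi_t\|\le\frac1{8\pi}\big(\|g_t'\|_2^2+\|u_t\|_2^2\big)+Mu_t(0)+CJ\big(\|g_t''\|_\infty+\|u_t'\|_\infty\big).
\]
Integrating with \eqref{eq:dirichlet} and \eqref{eq:gbounds} gives the first bound on $\cD$. It extends to all vectors because $e^{\pm q\Lambda Y}$ is closed.

For the second bound we continue with $\psi_{\tau+s}=e^{\Delta sN\pm\cQ(g_\tau)}e^{-(\tau+s)\bH}\psi$ for $0\le s\le1/\Delta$. The operator $N$ commutes with $H_0$ and $\cQ(g_\tau)$. Conjugation by $e^{\Delta sN}$ multiplies the creation and annihilation parts of each fermion operator by factors of at most $e$. The symmetric part of the generator is thus at least $H_0-\Delta N-\frac1{8\pi}\|g_\tau'\|_2^2-CJ\ge-C$. Hence $\|\psi_{\tau+1/\Delta}\|\le C\|\psi_\tau\|$.
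\end{proof}

\subsection{Decay of Spin Flips}
For $0<\gamma\le1$ and $0<h_1\le h_0$, we say that $\mathsf M(\gamma,h_1)$ holds if
\[
\Psi(h)\le\tfrac12(1-\gamma)|h|\qquad\text{for }|h|\le h_1 .
\]

\begin{prop}\label{prop:decay}
Assume $\mathsf M(\gamma,h_1)$, and let $0<E<\kappa=h_1/6$. Then
\begin{align}
\|P_{\gamma E}S^+P_{\gamma E}\|&\le e^{C(\gamma+J)}(E/\kappa)^{\gamma^2},\label{eq:decayS}\\
\|P_EA^+P_E\|&\le C(E/\kappa)^{\gamma^2}\qquad\text{for }A\in\{S,W\}.\label{eq:decayW}
\end{align}
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:exp} with $\tau=1/E$, $q=2\gamma$ and $M=\frac12(1-\gamma)$. For these values,
\[
-q\Lambda+2\Gamma=-\gamma^2\Lambda+\gamma^2 .
\]
Since $S^+=e^{-q\Lambda}e^{q\Lambda Y}S^+e^{-q\Lambda Y}$ and $\|S^+\|=1$, we get
\[
\|e^{-\tau\bH}S^+e^{-\tau\bH}\|\le e^{-q\Lambda}\|e^{q\Lambda Y}e^{-\tau\bH}\|\,\|e^{-q\Lambda Y}e^{-\tau\bH}\|\le e^{-\gamma^2\Lambda+\gamma^2+CJ}.
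\]
This implies both bounds for $S$, because $\|e^{\tau\bH}P_{E'}\|\le e^{\tau E'}$.

The operator $W^+$ has charge one under global rotations about the third axis. Hence $e^{-q\Lambda Y}W^+e^{q\Lambda Y}=e^{-q\Lambda}(K^++B)$. Here $B$ arises from $W^+-K^+$ by multiplying the form factors $\varphi$ and $x\varphi$ by $e^{\pm q(\ell-\Lambda)/2}$. These multipliers grow at most polynomially, uniformly in $\kappa$ and $\tau$, so $\|B\|\le CJ$. Consequently $\|e^{-N}(K^++B)e^{-N}\|\le C$. The second bound of Lemma~\ref{lem:exp} now gives \eqref{eq:decayW} for $W$ in the same way.
\end{proof}

\section{Iteration of the Moment Bound}\label{sec:iteration}

We now use Proposition~\ref{prop:decay} to improve its own assumption. We write $\langle A\rangle_\psi=\langle\psi,A\psi\rangle$ and begin with two observations.

By \eqref{eq:W}, we have $|\langle W^1\rangle_\psi|\le C(1+\langle\bH\rangle_\psi)$ for unit vectors $\psi$. So for small $h$, the quantity $h\langle W^1\rangle_\psi-\langle\bH\rangle_\psi$ is negative unless $\langle\bH\rangle_\psi\le C_1|h|$, for a suitable constant $C_1$. Using \eqref{eq:W} again, we find for $|h|\le h_0$
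\begin{equation}\label{eq:variational}
\Psi(h)\le|h|\sup\big\{|\langle W^+\rangle_\psi|:\ \|\psi\|=1,\ \langle\bH\rangle_\psi\le C_1|h|\big\}+CJh^2 .
\end{equation}
Next, let $A$ be a component of $S$ or $W$. Then $(1+\bH)^{-1/2}A(1+\bH)^{-1/2}$ is bounded, and for $0<E\le1$ we have $(1+\bH)(1-P_E)\le2\bH/E$. Hence, for $\|\psi\|\le1$,
\begin{equation}\label{eq:truncation}
\big|\langle A\rangle_\psi-\langle A\rangle_{P_E\psi}\big|\le C\big(\langle\bH\rangle_\psi/E\big)^{1/2}\big(1+\langle\bH\rangle_\psi\big)^{1/2}.
\end{equation}

These two facts suffice to prove that the susceptibility is finite. The following lemma is needed only to obtain the scale $e^{-C/J}$, and it concerns the Kondo model alone.

\begin{lem}\label{lem:doubling}
There are $0<\gamma_*\le\frac12$ and $C$ such that, for $c_0J\le\gamma\le\gamma_*$, the property $\mathsf M(\gamma,h_1)$ implies $\mathsf M(2\gamma,e^{-C/\gamma}h_1)$.
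\end{lem}

\begin{proof}
Let $a\ge1$, to be fixed at the end. The constants $C$ and $C_2$ in the estimates below do not depend on $a$. Put $E=\frac16\gamma e^{-a/\gamma}h_1$. Since $J\le\gamma/c_0$, the bound \eqref{eq:decayS} gives
\begin{equation}\label{eq:smallS}
\|P_ES^+P_E\|\le e^{(C-a)\gamma}.
\end{equation}
For a free spin, expectation values of $S^+$ are at most $\frac12\|S^+\|$. We have to recover this factor $\frac12$, up to an error $O(\gamma)$. To this end we use the operator $Y$ from \eqref{eq:Y} at a lower range of energies, namely with
\[
\kappa=\gamma^2E,\qquad \tau=e^{1/\gamma}/\kappa,\qquad\text{so that }\Lambda=1/\gamma .
\]

Let $\phi$ be a vector in the range of $P_{1/\tau}$ with $\|\phi\|\le1$. Lemma~\ref{lem:exp} with $q=\sqrt\gamma$ and $M=\frac12$ shows that $\|e^{(\pm Y-1/2)/\sqrt\gamma}\phi\|\le C$. Therefore
\begin{equation}\label{eq:tail}
\big\|(|Y|-\tfrac12)_+^2\,\phi\big\|\le C\gamma .
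\end{equation}
Define $\Pi_\pm=\frac12(1\pm e^{i\pi(Y-1/2)})$ and $\phi_\pm=\Pi_\pm\phi$. Then $\|\phi_+\|^2+\|\phi_-\|^2\le1$. From $YS^+=S^+(Y+1)$ we obtain
\begin{align*}
S^+-\Pi_+^*S^+\Pi_-&=S^+\sin^2\big(\tfrac\pi2(Y+\tfrac12)\big)\\
&=S^+\mathbf 1_{Y<-1/2}\sin^2\big(\tfrac\pi2(Y+\tfrac12)\big)+\mathbf 1_{Y>1/2}\sin^2\big(\tfrac\pi2(Y-\tfrac12)\big)S^+ .
\end{align*}
Both functions of $Y$ in the last line are bounded by $C(|Y|-\frac12)_+^2$. So \eqref{eq:tail} gives
\[
\big|\langle S^+\rangle_\phi-\langle\phi_+,S^+\phi_-\rangle\big|\le C\gamma .
\]

Next, we add the two identities \eqref{eq:rotation} for $g=\ell/\Lambda$ and $\zeta=\pm i\pi$. The terms linear in $\cJ$ cancel. Since $\|g'\|_2^2+\|g''\|_\infty\le C\kappa$, we find
\[
e^{-i\pi Y}\bH e^{i\pi Y}+e^{i\pi Y}\bH e^{-i\pi Y}\le2\bH+C\kappa .
\]
Both summands on the left are nonnegative. Hence $\langle\bH\rangle_{\phi_\pm}\le C\kappa$, and so $\|(1-P_E)\phi_\pm\|\le C\gamma$. Together with \eqref{eq:smallS} and $\|\phi_+\|\|\phi_-\|\le\frac12$, this yields
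\[
|\langle S^+\rangle_\phi|\le\tfrac12e^{(C-a)\gamma}+C\gamma .
\]

Finally, let $|h|\le h_2=\gamma^2/\tau$, and let $\psi$ be a unit vector with $\langle\bH\rangle_\psi\le C_1|h|$. Then $\phi=P_{1/\tau}\psi$ satisfies $\|\psi-\phi\|\le C\gamma$. By \eqref{eq:W}, we also have $|\langle W^+-S^+\rangle_\psi|\le C\gamma$. Thus \eqref{eq:variational} gives
\[
\Psi(h)\le\big(\tfrac12e^{(C_2-a)\gamma}+C_2\gamma\big)|h|
\]
for some constant $C_2$. Choose $a=5C_2+4$ and $\gamma_*=1/a$. Since $e^{-y}\le1-y/2$ on $[0,1]$, the bracket is at most $\frac12(1-2\gamma)$. It remains to note that $h_2=\frac16\gamma^5e^{-(a+1)/\gamma}h_1$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorems~\ref{thm:kondo} and~\ref{thm:anderson}}]
For the Kondo model, Proposition~\ref{prop:moment} provides $\mathsf M(c_0J,h_0)$, where we may assume $c_0J_1\le1$. We apply Lemma~\ref{lem:doubling} repeatedly until $\gamma\ge\gamma_*$. Because $\sum_{n\ge0}C/(2^nc_0J)\le C/J$, we arrive at
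\[
\mathsf M(\gamma_*,h_*)\qquad\text{with}\qquad h_*\ge e^{-C/J}.
\]
For the Anderson model, Proposition~\ref{prop:moment} directly gives $\mathsf M(\gamma_*,h_*)$ for some $\gamma_*,h_*>0$. From here on the two models are treated together.

Let $0<|h|\le ch_*$. We combine \eqref{eq:variational}, \eqref{eq:truncation} and \eqref{eq:decayW} with $E=(|h|h_*)^{1/2}$, and obtain
\[
\Psi(h)\le C|h|\,\big(|h|/h_*\big)^{\gamma_*^2/4}.
\]
Hence, for each $0<p<1$, the property $\mathsf M(\sqrt p,c_ph_*)$ holds with some $c_p>0$ that does not depend on $J$. We apply \eqref{eq:decayW} once more. By rotation invariance, $\|P_EA^aP_E\|=\|P_EA^1P_E\|\le\|P_EA^+P_E\|$. By \eqref{eq:W}, these norms are at most $C$ for $E\le1$. Therefore
\begin{equation}\label{eq:final}
\|P_EA^aP_E\|\le C_p\min\big\{1,(E/h_*)^p\big\}\qquad\text{for }A\in\{S,W\},\ 0<E\le1 .
\end{equation}
Since $S^a$ is bounded, this proves (iii) for every $T_*\le h_*$.

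Now let $A$ be $S^3$ or $W^3$, and put $w_n=\|P_{2^{-n}}AP_{2^{-n}}\|$. By \eqref{eq:final} with $p=\frac34$, we have $w_n\to0$ and
\[
\sum_{n\ge0}2^nw_n^2\le C/h_* .
\]
For a unit vector $\psi$ in the form domain of $H$, let $\psi_n=(P_{2^{-n}}-P_{2^{-n-1}})\psi$. Then $\sum_n2^{-n-1}\|\psi_n\|^2\le\langle\bH\rangle_\psi$. Telescoping and the Cauchy--Schwarz inequality give
\[
|\langle A\rangle_{P_1\psi}|\le2\sum_{n\ge0}w_n\|\psi_n\|\le C\big(\langle\bH\rangle_\psi/h_*\big)^{1/2}.
\]
With \eqref{eq:truncation} for $E=1$, we conclude that
\[
|\langle A\rangle_\psi|\le C\big(\langle\bH\rangle_\psi/h_*\big)^{1/2}+C\langle\bH\rangle_\psi .
\]
Hence $hA\le\bH+Ch^2/h_*$ for $|h|\le c$.

For $A=S^3$ this is the upper bound in (i) for small $h$. For $|h|>c$ it follows from $\Psi_\loc(h)\le|h|/2$. For $A=W^3$ it gives the upper bound on $\Psi$ in (ii), by \eqref{eq:W}. The function $h\mapsto E_0-\inf\spec(H-hA)$ is even and convex and vanishes at $0$, so it is nonnegative. This gives $\Psi_\loc\ge0$ and $\Psi(h)\ge-CJh^2$.

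We may thus take $T_*=h_*/C$. In the Kondo model this is at least $e^{-C'/J}$ for a suitable $C'$, because $J\le J_1$.
\end{proof}

\appendix
\section{Convergence of Finite Systems}\label{app}

\begin{lem}\label{lem:limit}
Let $\mu_n\to\mu$ weakly, where all of these are probability measures supported in a common compact set. If $\mu$ has no atom at $\pm h/2$, then $e(h)$ for $\mu_n$ converges to $e(h)$ for $\mu$. If $\mu$ has no atom at $0$, the same holds for $e_\loc(h)$, for every $h$.
\end{lem}

\begin{proof}
We treat $e(h)$. For $e_\loc(h)$, replace the Fermi levels $\pm h/2$ by $0$ throughout.

Let $\eps_n$ and $\eps$ be the quantile functions of $\mu_n$ and $\mu$ on $(0,1)$. Then $\eps_n\to\eps$ almost everywhere. Up to uncoupled modes, all the models can be realized over $L^2(0,1)$, with these functions as one-particle energies and with the orbital $1$.

Fix $0<\delta<1$. Let $G_n\subset(0,1)$ be the set on which $(\eps_n-\nu)/(\eps-\nu)\in[1-\delta,1+\delta]$ for both values $\nu=\pm h/2$. Its Lebesgue measure tends to $1$. Replacing the orbital by $\mathbf 1_{G_n}$ therefore changes $V$, and hence both energies, by $o(1)$.

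After this replacement the modes outside $G_n$ are uncoupled and can be dropped. On $G_n$ the two Fermi seas coincide, and the free Hamiltonians satisfy $(1-\delta)H_0\le H_0^{(n)}\le(1+\delta)H_0$. For bounded selfadjoint $B$ we have $(1\pm\delta)H_0+B=(1\pm\delta)(H_0+B)\mp\delta B$ and $|\inf\spec(H_0+B)|\le\|B\|$. So the two energies differ by at most $2\delta\|B\|$, where $B=V-hS^3$ has norm bounded uniformly in $n$. Let $n\to\infty$ and then $\delta\to0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Affleck} I.~Affleck, A current algebra approach to the Kondo effect, \emph{Nucl. Phys. B} 336 (1990), 517--532.

\bibitem{ACCN} M.~Aizenman, J.~T.~Chayes, L.~Chayes, C.~M.~Newman, Discontinuity of the magnetization in one-dimensional $1/|x-y|^2$ Ising and Potts models, \emph{J. Stat. Phys.} 50 (1988), 1--40.

\bibitem{AndersonModel} P.~W.~Anderson, Localized magnetic states in metals, \emph{Phys. Rev.} 124 (1961), 41--53.

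\bibitem{AndersonScaling} P.~W.~Anderson, A poor man's derivation of scaling laws for the Kondo problem, \emph{J. Phys. C} 3 (1970), 2436--2441.

\bibitem{AYH} P.~W.~Anderson, G.~Yuval, D.~R.~Hamann, Exact results in the Kondo problem II, \emph{Phys. Rev. B} 1 (1970), 4464--4473.

\bibitem{Andrei} N.~Andrei, Diagonalization of the Kondo Hamiltonian, \emph{Phys. Rev. Lett.} 45 (1980), 379--382.

\bibitem{BGJ} G.~Benfatto, G.~Gallavotti, I.~Jauslin, Kondo effect in a fermionic hierarchical model, \emph{J. Stat. Phys.} 161 (2015), 1203--1230.

\bibitem{BHM} I.~Benjamini, O.~H\"aggstr\"om, E.~Mossel, On random graph homomorphisms into $\mathbb Z$, \emph{J. Combin. Theory Ser. B} 78 (2000), 86--114.

\bibitem{BHKP} V.~Betz, B.~Hinrichs, M.~N.~Kraft, S.~Polzer, On the Ising phase transition in the infrared-divergent spin boson model, arXiv:2501.19362.

\bibitem{Bhattacharya} D.~Bhattacharya, Universal critical jump for inverse-square Ising ferromagnets, arXiv:2610.36131.

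\bibitem{CR} A.~L.~Carey, S.~N.~M.~Ruijsenaars, On fermion gauge groups, current algebras and Kac--Moody algebras, \emph{Acta Appl. Math.} 10 (1987), 1--86.

\bibitem{Davies} E.~B.~Davies, Explicit constants for Gaussian upper bounds on heat kernels, \emph{Amer. J. Math.} 109 (1987), 319--333.

\bibitem{FKG} C.~M.~Fortuin, P.~W.~Kasteleyn, J.~Ginibre, Correlation inequalities on some partially ordered sets, \emph{Commun. Math. Phys.} 22 (1971), 89--103.

\bibitem{HHS} D.~Hasler, B.~Hinrichs, O.~Siebert, On existence of ground states in the spin boson model, \emph{Commun. Math. Phys.} 388 (2021), 419--433.

\bibitem{HP} B.~Hinrichs, S.~Polzer, Wiener-type theorems for the Laplace transform. With applications to ground state problems, arXiv:2511.02867.

\bibitem{KomaTasaki} T.~Koma, H.~Tasaki, Decay of superconducting and magnetic correlations in one- and two-dimensional Hubbard models, \emph{Phys. Rev. Lett.} 68 (1992), 3248--3251.

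\bibitem{Kondo} J.~Kondo, Resistance minimum in dilute magnetic alloys, \emph{Prog. Theor. Phys.} 32 (1964), 37--49.

\bibitem{Mattis} D.~C.~Mattis, Symmetry of ground state in a dilute magnetic metal alloy, \emph{Phys. Rev. Lett.} 19 (1967), 1478--1481.

\bibitem{MattisLieb} D.~C.~Mattis, E.~H.~Lieb, Exact solution of a many-fermion system and its associated boson field, \emph{J. Math. Phys.} 6 (1965), 304--312.

\bibitem{MS} O.~A.~McBryan, T.~Spencer, On the decay of correlations in $SO(n)$-symmetric ferromagnets, \emph{Commun. Math. Phys.} 53 (1977), 299--302.

\bibitem{Nozieres} P.~Nozi\`eres, A ``Fermi-liquid'' description of the Kondo problem at low temperatures, \emph{J. Low Temp. Phys.} 17 (1974), 31--42.

\bibitem{ND} P.~Nozi\`eres, C.~T.~De~Dominicis, Singularities in the X-ray absorption and emission of metals III, \emph{Phys. Rev.} 178 (1969), 1097--1107.

\bibitem{Schotte} K.~D.~Schotte, U.~Schotte, Tomonaga's model and the threshold singularity of X-ray spectra of metals, \emph{Phys. Rev.} 182 (1969), 479--482.

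\bibitem{Spohn} H.~Spohn, Ground state(s) of the spin-boson Hamiltonian, \emph{Commun. Math. Phys.} 123 (1989), 277--304.

\bibitem{Wiegmann} P.~B.~Wiegmann, Exact solution of the $s$--$d$ exchange model at $T=0$, \emph{JETP Lett.} 31 (1980), 364--370.

\bibitem{Wilson} K.~G.~Wilson, The renormalization group: critical phenomena and the Kondo problem, \emph{Rev. Mod. Phys.} 47 (1975), 773--840.

\bibitem{Yoo} J.~Yoo, S.~Chandrasekharan, R.~K.~Kaul, D.~Ullmo, H.~U.~Baranger, On the sign problem in the Hirsch--Fye algorithm for impurity problems, \emph{J. Phys. A} 38 (2005), 10307--10310.

\end{thebibliography}

\end{document}
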